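\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\link}{\mathrm{link}}
\DeclareMathOperator{\ex}{ex}

\title{Tur\'an densities for suspensions of large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fix a positive integer $t$. How dense can a $3$-uniform hypergraph be if the link of each vertex is $t$-partite, or if we only know that no link contains $K_{t+1}$? The first question is due to F\"uredi, and the second asks for the Tur\'an density of the suspension of $K_{t+1}$. We prove that when $q=t-1$ is at least $1000$, both densities are at most $q^2/(q^2+q+2)$, with equality exactly when there is a projective plane of order~$q$. The proof extends a Lagrangian argument for matroid basis hypergraphs to arbitrary $3$-uniform hypergraphs.
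\end{abstract}

\section{Introduction}\label{sec: introduction}

For a $3$-graph $\cH$ and a vertex $x$, the \emph{link} $\cH_x$ is the graph of pairs that form an edge with $x$. This note studies how many edges $\cH$ can have when its links have bounded chromatic number or bounded clique number. Let $\pi_{\link}(t)$ be the limit, as $n\to\infty$, of the largest edge density of an $n$-vertex $3$-graph whose links are all $t$-partite. For an $r$-graph $\cF$, let $\ex(n,\cF)$ be the largest number of edges in an $n$-vertex $\cF$-free $r$-graph, and let
\[ \pi(\cF)=\lim_{n\to\infty}\frac{\ex(n,\cF)}{\binom nr}. \]
The \emph{suspension} $\cS(F)$ of a graph $F$ is the $3$-graph obtained by adding one new vertex to every edge of $F$, and we abbreviate $\cS(K_k)$ to $\cJ_k$. A $3$-graph is $\cJ_{t+1}$-free precisely when none of its links contains $K_{t+1}$, so Tur\'an's theorem gives
\[ \pi_{\link}(t)\le \pi(\cJ_{t+1})\le 1-\frac1t. \]

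\begin{problem}\label{prob: main}
Let $t\ge 2$ be an integer.
\begin{enumerate}[$(i)$]
\item Find $\pi_{\link}(t)$.
\item Find $\pi(\cJ_{t+1})$.
\end{enumerate}
\end{problem}

Part $(i)$ is the $t$-partite link problem of F\"uredi (see \cite{HHLZZ}). It extends the conjecture of Erd\H{o}s and S\'os that $\pi_{\link}(2)=1/4$ (see \cite{FranklFuredi}). For part $(ii)$, Bollob\'as, Leader, and Malvenuto \cite{BLM} conjectured that $\pi(\cJ_4)=1/2$, and Falgas-Ravry and Vaughan \cite{FRV} used flag algebras to show that $\pi(\cJ_4)<0.505$. When $q=t-1$ is the order of a projective plane, a recursive construction of Goldwasser (see \cite{HHLZZ}) shows that both densities are at least
\[ \rho_q=\frac{q^2}{q^2+q+2}=1-\frac1t-\frac{2}{t^2}+O(t^{-3}). \]
In the other direction, Hou, Hou, Liu, Zeng, and Zhang \cite{HHLZZ} recently proved the upper bound $1-t^{-1}-t^{-2}/12$. As far as we know, neither density has been determined for any $t\ge2$.

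We solve both parts of Problem \ref{prob: main} whenever $t-1$ is a large prime power. The solution comes from a bound on the Tur\'an number that holds for every $n$.

\begin{theorem}\label{thm: number}
Let $q\ge 1000$ and $n\ge2$ be integers. Then
\[ \ex(n,\cJ_{q+2})\le \frac{q^2}{q^2+q+2}\binom{n+1}{3}, \]
with equality if and only if $n$ is a power of $q^2+q+1$ and there is a projective plane of order $q$.
\end{theorem}

Theorem \ref{thm: extremal} describes all $3$-graphs that attain this bound. When there is no plane of order $q$, the bound cannot even be attained asymptotically.

\begin{theorem}\label{thm: density}
Let $q\ge1000$ be an integer. If there is a projective plane of order $q$, and in particular if $q$ is a prime power, then
\[ \pi_{\link}(q+1)=\pi(\cJ_{q+2})=\frac{q^2}{q^2+q+2}. \]
Otherwise, both densities are strictly smaller than $q^2/(q^2+q+2)$.
\end{theorem}

Thus an explicit answer to Problem \ref{prob: main} for all large $t$ would decide which large integers are orders of projective planes. We do not determine the densities when no plane exists, and the cases with $q<1000$ remain open. The constant $1000$ has not been optimized.

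Theorem \ref{thm: density} has two further consequences. The first is an Erd\H{o}s--Stone type statement for suspensions.

\begin{corollary}\label{cor: suspension}
Let $q\ge1000$ be a prime power. Then $\pi(\cS(F))=q^2/(q^2+q+2)$ for every graph $F$ with chromatic number $q+2$.
\end{corollary}

The second concerns the \emph{daisy} $\cD_r(2,k)$, the $r$-graph obtained by adding the same $r-2$ new vertices to every edge of $K_k$. Ellis, Ivan, and Leader \cite{EIL} proved that $\pi(\cD_r(2,q+2))\ge\prod_{i\ge1}(1-q^{-i})$ for all $r\ge2$ and all prime powers $q$. For large $q$, we find that their bound is within $3q^{-3}$ of the truth in every uniformity $r\ge3$.

\begin{corollary}\label{cor: daisy}
Let $q\ge1000$ be a prime power and let $r\ge3$. Then
\[ 1-q^{-1}-q^{-2}\le\pi(\cD_r(2,q+2))\le 1-q^{-1}-q^{-2}+3q^{-3}. \]
\end{corollary}

Our proof is modeled on work of van der Pol, Walsh, and Wigal \cite{PWW}, who solved the Tur\'an problem for $\cD_r(2,q+2)$, with $q$ a prime power, within the class of matroid basis hypergraphs. In rank $3$ their argument has two steps. At a weighting that maximizes the Lagrangian, all links have the same density, and a heavy parallel class makes this density small. By a theorem of Kung \cite{Kung} there are at most $q^2+q+1$ parallel classes, so one of them is heavy. A general $3$-graph has no parallel classes. We instead call two vertices parallel if their codegree is unusually small, and we prove versions of both steps with error terms that are linear in two parameters measuring the departure from a matroid. When the two inequalities are combined, both parameters appear with a favorable sign. This is why the result is exact.

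Section \ref{sec: preliminaries} contains the background on hypergraphs and matroids, the lower bound construction, and the form of the Lagrangian that we need. In Section \ref{sec: graphs} we prove a stability lemma for $K_{t+1}$-free graphs. We apply it to links in Section \ref{sec: main} to obtain the upper bound. In Section \ref{sec: equality} we study the cases of equality and deduce the results above, and Section \ref{sec: future} collects some open problems.

\section{Preliminaries}\label{sec: preliminaries}

Throughout, $q\ge2$ is an integer, and we write
\[ N=q^2+q+1,\qquad \tau=\frac{q}{q+1},\qquad \rho_q=\frac{q^2}{N+1}=\tau\cdot\frac{N-1}{N+1}. \]
General background on Tur\'an densities can be found in \cite{Keevash}.

\subsection{Hypergraphs}

Let $\cH$ be a $3$-graph on a finite set $V$, with $|\cH|$ edges. We write $xyz\in\cH$ if $\{x,y,z\}$ is an edge, so $xyz\notin\cH$ whenever two of $x,y,z$ coincide. We regard the link $\cH_x$ as a graph on all of $V$, in which $x$ is isolated.

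Given nonnegative weights $\mu$ on $V$, the \emph{weight} of an ordered tuple of vertices is the product of the weights of its entries, and the weight of a set of vertices or tuples is the sum of the weights of its members. Tuples may have repeated entries. If $\mu(V)=1$, then we call $\mu$ a \emph{distribution} and write $\bE\varphi=\sum_v\mu(v)\varphi(v)$.

For a graph $G$ on $V$, let $e_G(A,B)$ be the weight of the set of adjacent pairs in $A\times B$, and let $e_G(A)=e_G(A,A)$. We write $e_x$ for $e_{\cH_x}$. A \emph{non-edge} of $G$ is an ordered pair of non-adjacent vertices; this includes the pairs $(v,v)$. We use Tur\'an's theorem in its weighted form.

\begin{theorem}[Motzkin and Straus \cite{MotzkinStraus}]\label{thm: MS}
If $G[A]$ is $K_{k+1}$-free, then $e_G(A)\le(1-1/k)\mu(A)^2$. Equivalently, the non-edges in $A\times A$ have weight at least $\mu(A)^2/k$.
\end{theorem}

\subsection{Matroids}

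A simple rank-$3$ matroid can be described by its points and lines: any two points lie on exactly one line, and no line contains all of the points. The edges of its \emph{basis hypergraph} are the non-collinear triples. A projective plane of order $q$ is such a matroid with $N$ points in total and $q+1$ points on each line. The next lemma is the rank-$3$ case of Kung's theorem \cite{Kung}, stated for hypergraphs.

\begin{lemma}\label{lem: Kung}
Let $\cH$ be a $\cJ_{q+2}$-free $3$-graph with at least one edge. Suppose that there are no distinct vertices $x,v,y,z$ with $xyz\in\cH$ and $xvy,xvz\notin\cH$. Then $\cH$ has at most $N$ vertices. If it has exactly $N$ vertices, then it is the basis hypergraph of a projective plane of order $q$.
\end{lemma}

\begin{proof}
For each $x$, non-adjacency in $\cH_x$ is an equivalence relation on $V-x$. It has at most $q+1$ classes, because $\cH_x$ is $K_{q+2}$-free. For $x\ne y$, call $\ell(x,y)=\{z\colon xyz\notin\cH\}$ a line. It consists of $x$ and the class of $y$ in $\cH_x$. Hence $\ell(x,y)=\ell(y,x)$, and $\ell(x,z)=\ell(x,y)$ for all $z\in\ell(x,y)-x$. It follows that any two vertices lie on exactly one line, that the edges are the non-collinear triples, and that each vertex is on at most $q+1$ lines.

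Since $\cH$ has an edge, every line $\ell$ misses some vertex. That vertex is joined to the points of $\ell$ by distinct lines, so $|\ell|\le q+1$. Counting along the lines through any one vertex gives $|V|\le1+(q+1)q=N$, and if equality holds then every line has $q+1$ points.
\end{proof}

\subsection{Iterated blow-ups}

We now describe Goldwasser's construction. Let $\sfP_0$ consist of the one-vertex $3$-graph. For $k\ge1$, a member of $\sfP_k$ is obtained from a projective plane of order $q$ by replacing the points with disjoint members of $\sfP_{k-1}$, and adding all triples whose vertices come from three non-collinear points.

\begin{proposition}\label{prop: construction}
Every $\cH\in\sfP_k$ has $n=N^k$ vertices and $\rho_q\binom{n+1}{3}$ edges, and all of its links are $(q+1)$-partite.
\end{proposition}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, let $m=N^{k-1}$. The plane has $N(N-1)q^2$ ordered non-collinear triples, so induction gives
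\[ 6|\cH|=N(N-1)q^2m^3+N\rho_q(m^3-m)=\rho_q(n^3-n). \]
The link of a vertex $x$ is the disjoint union of a link in a member of $\sfP_{k-1}$ and a complete $(q+1)$-partite graph, whose parts correspond to the lines through the point of $x$.
\end{proof}

Because the construction is recursive, we use a recursive version of the Lagrangian; compare the Lagrangians of patterns in \cite{Pikhurko}. Let $p_{\cH}(\mu)=\sum_{e\in\cH}\prod_{x\in e}\mu(x)$, and define
\[ \Lambda(\cH)=\max_{\mu}\frac{6p_{\cH}(\mu)}{1-\sum_x\mu(x)^3}, \]
where $\mu$ ranges over all distributions and the quotient is taken to be $0$ at a point mass. If the largest weight is $1-a$, then the numerator is at most $3a^2$ and the denominator is at least $a$. So the quotient is continuous and the maximum is attained. We call a maximizing distribution \emph{optimal}. If $\cH$ has $n$ vertices, then the uniform distribution shows that
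\begin{equation}\label{eq: uniform}
|\cH|\le\Lambda(\cH)\binom{n+1}{3}.
\end{equation}

\begin{lemma}\label{lem: optimal}
Let $\cH$ be a $3$-graph on $V$, let $g=\Lambda(\cH)$, and let $\mu$ be an optimal distribution with all weights positive. For $x\in S\subseteq V$, let $f_x(S)=e_x(S)+g\mu(x)^2$. Then
\begin{enumerate}[$(i)$]
\item $f_x(V)=g$ for all $x\in V$, and
\item $\sum_{x\in S}\mu(x)f_x(S)\le g\mu(S)^3$ for all $S\subseteq V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homogeneous polynomial
\[ Q(\nu)=g\Big(\sum_x\nu(x)\Big)^3-6p_{\cH}(\nu)-g\sum_x\nu(x)^3 \]
is nonnegative for $\nu\ge0$ and vanishes at $\mu$. So its partial derivatives $3g-3f_x(V)$ at $\mu$ are zero, which gives $(i)$. For $(ii)$, evaluate $Q$ at the vector that agrees with $\mu$ on $S$ and is zero elsewhere.
\end{proof}

\section{$K_{t+1}$-free graphs}\label{sec: graphs}

In this section we show that a $K_{t+1}$-free graph whose density is within $\eps$ of $1-1/t$ becomes $t$-partite after deleting vertices of weight at most $4t\eps$. Closely related stability results are due to Andr\'asfai, Erd\H{o}s, and S\'os \cite{AES} and F\"uredi \cite{Furedi}. Our application needs vertex deletion together with a good dependence on $t$, so we give a direct proof.

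For a graph $G$ with a distribution $\mu$, let $h(v)$ be the weight of the set of vertices not adjacent to $v$, including $v$ itself. We start from a weighted form of the bound of Caro \cite{Caro} and Wei \cite{Wei}.

\begin{lemma}\label{lem: CaroWei}
Let $G$ be a graph with a positive distribution $\mu$, and let $\varphi$ be a real function on its vertices. Then $G$ has a clique $I$ with $\sum_{v\in I}\varphi(v)\ge\bE[\varphi/h]$. In particular, if $G$ is $K_{t+1}$-free, then $\bE[1/h]\le t$.
\end{lemma}

\begin{proof}
Give each vertex $v$ an independent exponential random variable of rate $\mu(v)$. Let $I$ consist of those $v$ whose variable is smaller than that of every other vertex not adjacent to $v$. Then $I$ is a clique, and it contains $v$ with probability $\mu(v)/h(v)$. Now take expectations.
\end{proof}

\begin{lemma}\label{lem: stability}
Let $G$ be a $K_{t+1}$-free graph on $V$ with positive weights $\mu$. Let $m=\mu(V)$ and $\eps=(1-1/t)m^2-e_G(V)$. Then $G$ has disjoint stable sets $C_1,\dots,C_t$, possibly empty, with union $C$, such that
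\begin{enumerate}[$(i)$]
\item $m\cdot\mu(V-C)\le4t\eps$, and
\item the non-edges outside $\bigcup_iC_i\times C_i$ have weight at most $9\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity we may take $m=1$. Let $s=th$, so that $\bE s=1+t\eps$. Choose a clique $I$ that maximizes $\Phi(I)=\sum_{v\in I}(4/t-h(v))$, and let $k(u)$ be the number of vertices of $I$ not adjacent to $u$. Lemma \ref{lem: CaroWei} gives $\Phi(I)\ge\bE[4/s]-1$. Since $|I|\le t$, we get
\begin{equation}\label{eq: k}
\bE k=\sum_{v\in I}h(v)=\frac{4|I|}{t}-\Phi(I)\le5-\bE[4/s].
\end{equation}

If $s(u)\le2$ then $k(u)\ge1$, since otherwise adding $u$ to $I$ would increase $\Phi$. For $v\in I$, let $C_v$ be the set of vertices $u$ with $s(u)\le2$ for which $v$ is the only vertex of $I$ not adjacent to $u$. If $u,u'\in C_v$ were adjacent, then replacing $v$ by $u$ and $u'$ would give a clique and increase $\Phi$ by at least $2/t+2/t-(4/t-h(v))>0$. So the sets $C_v$ are disjoint stable sets. We take these, padded with empty sets, as $C_1,\dots,C_t$.

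The indicator function of $V-C$ is at most $k-1+2\cdot\mathbf 1_{s>2}$. Also, the function $4(s-1)-(4-4/s)=4(s-1)^2/s$ is nonnegative, and is at least $2$ when $s>2$. Hence \eqref{eq: k} yields
\[ \mu(V-C)\le\bE\big[4-4/s+2\cdot\mathbf 1_{s>2}\big]\le4\,\bE[s-1]=4t\eps, \]
which is $(i)$. The non-edges have total weight $1/t+\eps$, and
\[ \sum_i\mu(C_i)^2\ge\frac{\mu(C)^2}{t}\ge\frac{1-2\mu(V-C)}{t}\ge\frac1t-8\eps. \]
This gives $(ii)$.
\end{proof}

\section{$\cJ_{q+2}$-free $3$-graphs}\label{sec: main}

Our aim in this section is to prove that $\Lambda(\cH)\le\rho_q$ for every $\cJ_{q+2}$-free $3$-graph $\cH$. Fix $q\ge1000$, and let
\[ t=q+1,\qquad\theta=0.008,\qquad w_0=1/3000. \]
Let $\cH$ be $\cJ_{q+2}$-free and let $g=\Lambda(\cH)$. Since $\rho_q=\tau-2\tau/(N+1)>\tau-2/(N-1)$, we may assume that
\begin{equation}\label{eq: dense}
g\ge\tau-\frac{2}{N-1}.
\end{equation}
Fix an optimal distribution $\mu$. Deleting the vertices of weight zero does not change $\Lambda(\cH)$, so we also assume that $\mu$ is positive on the vertex set $V$. We use the notation $f_x$ from Lemma \ref{lem: optimal}.

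\subsection{Parallel vertices}

For $x,y\in V$, let $h(x,y)=\mu(\{z\colon xyz\notin\cH\})$. We say that $x$ and $y$ are \emph{parallel} if $h(x,y)>\theta$. This relation is reflexive and symmetric, but it need not be transitive. Let $P(x)$ be the set of vertices parallel to $x$, and let
\[ L(x)=V-P(x),\qquad w(x)=\mu(P(x)). \]

\begin{lemma}\label{lem: small}
We have $g\le\tau$, and $w(x)\le w_0$ for all $x\in V$.
\end{lemma}

\begin{proof}
Since $x$ is isolated in $\cH_x$, Lemma \ref{lem: optimal}$(i)$ and Theorem \ref{thm: MS} give
\[ g(1-\mu(x)^2)=e_x(V)\le\tau(1-\mu(x))^2. \]
As $\mu(x)<1$, it follows that $g\le\tau$ and $\mu(x)\le(\tau-g)/(\tau+g)\le2/q^2$. By \eqref{eq: dense},
\[ \tau-e_x(V)=\tau-g+g\mu(x)^2\le\frac{2}{q^2+q}+\frac4{q^4}\le\frac2{q^2}. \]
Let $s(y)=th(x,y)$. Then $\bE s=t(1-e_x(V))\le1+2t/q^2$, while Lemma \ref{lem: CaroWei} applied to $\cH_x$ gives $\bE[1/s]\le1$. The function $s+1/s-2$ is nonnegative, and is at least $t\theta-2$ on $P(x)$. Therefore
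\[ w(x)\le\frac{2t}{q^2(t\theta-2)}=\frac{2}{q^2(\theta-2/t)}\le\frac{2}{10^6\cdot0.006}=w_0. \qedhere \]
\end{proof}

We compare the link of $x$ with a link in the construction by means of two parameters:
\[ \eps(x)=\tau(1-w(x))^2-e_x(L(x)),\qquad \sigma(x)=\frac{e_x(P(x),L(x))}{1-w(x)}. \]
Both are nonnegative, the first by Theorem \ref{thm: MS}. Write $\bar w$, $\bar\eps$, and $\bar\sigma$ for $\bE w$, $\bE\eps$, and $\bE\sigma$. In this notation, Lemma \ref{lem: optimal}$(i)$ says that every $x$ satisfies
\begin{equation}\label{eq: link}
g=\tau(1-w(x))^2-\eps(x)+2(1-w(x))\sigma(x)+f_x(P(x)).
\end{equation}
For each $x$, apply Lemma \ref{lem: stability} to $\cH_x[L(x)]$. Let $C_1(x),\dots,C_t(x)$ be the resulting stable sets, and let $C(x)$ be their union.

Two kinds of configurations cannot occur in a matroid, and we need to know that they are rare in $\cH$. A \emph{defect} is a tuple $(x,v,y,z)$ with
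\[ v,y,z\in L(x),\qquad xyz\in\cH,\qquad xvy,xvz\notin\cH. \]
A triple $(v,y,z)$ is \emph{intransitive} if $y,z\in P(v)$ but $y$ and $z$ are not parallel. Let $\delta$ be the weight of the set of defects, and let $\kappa$ be the weight of the set of intransitive triples.

\begin{lemma}\label{lem: defects}
We have $\delta\le0.144\,\bar\eps$ and $\kappa\le0.146\,\bar\eps+0.0007\,\bar\sigma$.
\end{lemma}

\begin{proof}
Fix $x$. In a defect $(x,v,y,z)$, the vertices $y$ and $z$ are adjacent in $\cH_x$, so at least one of the non-edges $(v,y)$ and $(v,z)$ lies outside $\bigcup_iC_i(x)\times C_i(x)$. By Lemma \ref{lem: stability}$(ii)$, the choices for this non-edge have weight at most $9\eps(x)$. The remaining vertex is not adjacent to $v$ in $\cH_x$, so its choices have weight at most $h(x,v)\le\theta$. Averaging over $x$ gives $\delta\le18\theta\bar\eps=0.144\,\bar\eps$.

Now let $(v,y,z)$ be intransitive. The vertices $x$ that satisfy $xyz\in\cH$ and are parallel to none of $v,y,z$ have weight at least $1-\theta-3w_0=0.991$. For each such $x$, either $(x,v,y,z)$ is a defect, or one of $xvy$ and $xvz$ is an edge. For fixed $v$, the triples $(x,y,z)\in L(v)\times P(v)\times P(v)$ with $xvy\in\cH$ have weight
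\[ w(v)\,e_v(P(v),L(v))\le w_0\sigma(v), \]
and the same holds for those with $xvz\in\cH$. Hence $0.991\kappa\le\delta+2w_0\bar\sigma$, and the second bound follows.
\end{proof}

\subsection{Two inequalities}

We now bound $\bar w$ from both sides. The upper bound corresponds to the Lagrangian step of \cite{PWW}. The new feature is that $P(x)$ may contain edges, which we control with Lemma \ref{lem: optimal}$(ii)$.

\begin{lemma}\label{lem: upper}
$g+(g+\tau)\bar w\le\tau-0.56\,\bar\eps+2.003\,\bar\sigma$.
\end{lemma}

\begin{proof}
Subtracting $gw(x)^2$ from both sides of \eqref{eq: link} and dividing by $1-w(x)$, we obtain
\begin{equation}\label{eq: linear}
g(1+w(x))\le\tau(1-w(x))-\eps(x)+2\sigma(x)+\frac{f_x(P(x))-gw(x)^2}{1-w(x)}.
\end{equation}
We will show that the last term has mean at most $3\kappa/(1-w_0)$.

For $x\in S$ with $\mu(S)\le w_0$, let
\[ R_x(S)=\frac{f_x(S)}{\mu(S)(1-\mu(S))}. \]
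Suppose that $x\in S\subseteq S'$ and $\mu(S')\le w_0$, and let $a=\mu(S'-S)$. We claim that
\begin{equation}\label{eq: R}
-\frac{a}{1-w_0}\le R_x(S')-R_x(S)\le\frac{2a}{1-w_0}.
\end{equation}
The upper bound holds because $f_x(S')\le f_x(S)+2a\mu(S')$ and $u(1-u)$ is increasing on $[0,w_0]$. For the lower bound, the inequalities $f_x(S')\ge f_x(S)$ and $1-\mu(S')\le1-\mu(S)$ give $R_x(S')\ge R_x(S)\mu(S)/\mu(S')$.So $R_x(S)-R_x(S')\le aR_x(S)/\mu(S')$, and this is at most $a/(1-w_0)$ because $f_x(S)\le\mu(S)^2$.

If $x$ and $y$ are parallel, then two applications of \eqref{eq: R} with $S=P(x)\cap P(y)$ give
\[ R_x(P(x))\le R_x(P(y))+\frac{2\mu(P(x)-P(y))+\mu(P(y)-P(x))}{1-w_0}. \]
Multiply by $\mu(x)\mu(y)$ and sum over all ordered parallel pairs $(x,y)$. Each of $\mu(P(x)-P(y))$ and $\mu(P(y)-P(x))$ contributes exactly $\kappa$. Using Lemma \ref{lem: optimal}$(ii)$ for the sets $P(y)$, we get
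\begin{align*}
\sum_x\mu(x)\frac{f_x(P(x))}{1-w(x)}
&\le\sum_y\frac{\mu(y)}{w(y)(1-w(y))}\sum_{x\in P(y)}\mu(x)f_x(P(y))+\frac{3\kappa}{1-w_0}\\
&\le\sum_y\mu(y)\frac{gw(y)^2}{1-w(y)}+\frac{3\kappa}{1-w_0},
\end{align*}
as required. By Lemma \ref{lem: defects}, $3\kappa/(1-w_0)\le0.44\,\bar\eps+0.003\,\bar\sigma$. Averaging \eqref{eq: linear} over $x$ completes the proof.
\end{proof}

The lower bound on $\bar w$ plays the role of Kung's theorem. In a matroid with at most $q+1$ lines through each point, a point off the line through $y$ and $z$ is determined by the lines that join it to $y$ and to $z$, so there are at most $q^2$ such points. We carry out a weighted version of this count in $\cH$.

\begin{lemma}\label{lem: lower}
$\bar w\ge1/N+1.006\,\bar\sigma-0.17\,\bar\eps$.
\end{lemma}

\begin{proof}
Let $T$ be the set of triples $(x,y,z)$ such that $xyz\in\cH$, both $x$ and $z$ lie in $C(y)$, and $x$ is not parallel to $z$. The entries of such a triple are pairwise non-parallel. Let $\gamma$ be the weight of $T$, and let
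\[ \gamma_0=\tau(1-\bar w)^2,\qquad\eta=(8t+1)\bar\eps+\bar\sigma. \]
By Lemma \ref{lem: stability}$(i)$,
\[ e_y(C(y))\ge e_y(L(y))-2\mu(L(y))\,\mu(L(y)-C(y))\ge\tau(1-w(y))^2-(8t+1)\eps(y). \]
A triple that fails only the last condition in the definition of $T$ has $xyz\in\cH$, $z\in P(x)$, and $y\in L(x)$. Such triples have weight at most $\bar\sigma$. Since $(1-w)^2$ is convex, we conclude that $\gamma\ge\gamma_0-\eta$.

Let $S(y,z)=\{x\colon(x,y,z)\in T\}$. Let $A$ be the weight of the set of tuples $(x,v,y,z)$ with
\[ x,v\in S(y,z)\qquad\text{and}\qquad xvy,xvz\notin\cH. \]
We estimate $A$ in two ways.

First fix $y$ and $z$ with $S=S(y,z)$ nonempty. Then $z\in C_j(y)$ for some $j$. Every vertex of $S$ is adjacent to $z$ in $\cH_y$, so $S$ is partitioned by the $q$ sets $S_i=S\cap C_i(y)$ with $i\ne j$. All $x,v\in S_i$ satisfy $xvy\notin\cH$. Every vertex of $S_i$ is also adjacent to $y$ in the $K_{q+2}$-free graph $\cH_z$, so $\cH_z[S_i]$ is $K_{q+1}$-free. By Theorem \ref{thm: MS}, the pairs $(x,v)\in S\times S$ with $xvy,xvz\notin\cH$ therefore have weight at least
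\[ \sum_{i\ne j}\frac{\mu(S_i)^2}{q}\ge\frac{\mu(S)^2}{q^2}. \]
The pairs $(y,z)$ with $S(y,z)$ nonempty are non-parallel, so they have weight at most $1-\bar w$. The Cauchy--Schwarz inequality and the bound $\gamma^2\ge2\gamma_0\gamma-\gamma_0^2$ now give
\begin{equation}\label{eq: A lower}
A\ge\frac{\gamma^2}{q^2(1-\bar w)}\ge\frac{\gamma_0(\gamma_0-2\eta)}{q^2(1-\bar w)}\ge\gamma_0\left(\frac{1-\bar w}{N-1}-\frac{2\eta}{q^2(1-w_0)}\right),
\end{equation}
where we used that $\tau/q^2=1/(N-1)$.

Next we bound $A$ from above. Every tuple counted by $A$ has $y,z\in L(x)$ and $xyz\in\cH$. Those with $v\in L(x)$ are defects, so they have weight at most $\delta$. Now fix $x$, and for $v\in P(x)$ let
\[ U(v)=\{y\in L(x)\colon xvy\notin\cH\},\qquad u(v)=\frac{\mu(U(v))}{1-w(x)}. \]
The pair $(y,z)$ must be adjacent in $\cH_x[U(v)]$, so by Theorem \ref{thm: MS} its choices have weight at most $\tau(1-w(x))^2u(v)^2$. Because $v$ is parallel to $x$, we have $1\ge u(v)\ge\theta-w_0\ge0.0076$. Hence
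\[ u(v)^2=1-(1+u(v))(1-u(v))\le1-1.0076\,(1-u(v)). \]
The definition of $\sigma$ gives $\sum_{v\in P(x)}\mu(v)(1-u(v))=\sigma(x)$, so
\[ A\le\delta+\tau\,\bE\big[(1-w)^2(w-1.0076\,\sigma)\big]. \]
The function $w(1-w)^2$ is concave on $[0,w_0]$, and $1.0076(1-w_0)^2\ge1.0069$. Since $\gamma_0\le\tau$, it follows that
\begin{equation}\label{eq: A upper}
A\le\delta+\gamma_0(\bar w-1.0069\,\bar\sigma).
\end{equation}

Finally, we compare \eqref{eq: A lower} and \eqref{eq: A upper}. As $q\ge1000$, we have $\gamma_0\ge0.998$, so $\delta/\gamma_0\le0.145\,\bar\eps$ by Lemma \ref{lem: defects}. We also have
\[ \frac{2\eta}{q^2(1-w_0)}\le0.017\,\bar\eps+0.0001\,\bar\sigma. \]
Therefore
\[ \frac{N}{N-1}\Big(\bar w-\frac1N\Big)=\bar w-\frac{1-\bar w}{N-1}\ge1.0068\,\bar\sigma-0.17\,\bar\eps, \]
and the lemma follows because $0.9999\le(N-1)/N\le1$.
\end{proof}

Putting the two inequalities together, we obtain the upper bound in a form that also gives stability.

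\begin{theorem}\label{thm: Lagrangian}
If $q\ge1000$ and $\cH$ is $\cJ_{q+2}$-free, then $\Lambda(\cH)\le\rho_q$. If in addition \eqref{eq: dense} holds and $\mu$ is a positive optimal distribution, then
\[ \Lambda(\cH)\le\rho_q-\frac{\bar\eps+\bar\sigma}{250}. \]
\end{theorem}

\begin{proof}
By the reductions at the start of this section, it is enough to prove the second statement. From \eqref{eq: dense} and Lemma \ref{lem: small} we have $1.997\le g+\tau\le2$. So Lemma \ref{lem: lower} gives
\[ (g+\tau)\bar w\ge\frac{g+\tau}{N}+2.008\,\bar\sigma-0.34\,\bar\eps. \]
Substituting this into Lemma \ref{lem: upper}, we find that
\[ g\cdot\frac{N+1}{N}\le\tau\cdot\frac{N-1}{N}-0.22\,\bar\eps-0.005\,\bar\sigma. \]
Now multiply by $N/(N+1)$ and recall that $\rho_q=\tau(N-1)/(N+1)$.
\end{proof}

\section{Projective planes}\label{sec: equality}

In this section we determine when the upper bound is attained, first exactly and then asymptotically. We keep the notation of Section \ref{sec: main}. Together with Proposition \ref{prop: construction}, the next result implies Theorem \ref{thm: number}.

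\begin{theorem}\label{thm: extremal}
Let $q\ge1000$, and let $\cH$ be a $\cJ_{q+2}$-free $3$-graph on $n\ge1$ vertices. Then $|\cH|\le\rho_q\binom{n+1}{3}$. If equality holds, then $\cH\in\sfP_k$ for some $k$.
\end{theorem}

\begin{proof}
The inequality follows from \eqref{eq: uniform} and Theorem \ref{thm: Lagrangian}. We treat equality by induction on $n$, the case $n=1$ being trivial. If $n\ge2$, then $g=\rho_q$ and the uniform distribution is optimal. By Theorem \ref{thm: Lagrangian} and Lemma \ref{lem: defects}, we have $\bar\eps=\bar\sigma=\delta=\kappa=0$.

Since $\kappa=0$, being parallel is an equivalence relation. Since $\bar\sigma=0$, no edge has exactly two vertices in one class. Since $\delta=0$, non-adjacency in $\cH_y[L(y)]$ is an equivalence relation for each $y$. Parallel vertices in $L(y)$ are non-adjacent in $\cH_y$, so they have the same neighbors in $L(y)$. Consequently, whether a triple from three different classes is an edge depends only on those classes. Let $\cH'$ be the subgraph induced by one vertex from each class. It has an edge because $\bar\eps=0$, so Lemma \ref{lem: Kung} applies to it. In particular, there are at most $N$ classes.

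Let $P$ be a class, with weight $w$. Averaging \eqref{eq: link} over $x\in P$ and using Lemma \ref{lem: optimal}$(ii)$ gives
\begin{equation}\label{eq: class}
g\le\tau(1-w)^2+gw^2,
\end{equation}
which is equivalent to $w\le(\tau-g)/(\tau+g)=1/N$. Hence there are exactly $N$ classes, each of weight $1/N$, and $\cH'$ is the basis hypergraph of a projective plane of order $q$. Moreover, equality holds in \eqref{eq: class}, and thus in Lemma \ref{lem: optimal}$(ii)$ for $S=P$. This says that $6|\cH[P]|=\rho_q(|P|^3-|P|)$. We finish by applying induction to each $\cH[P]$.
\end{proof}

For the asymptotic statement, we find a plane by sampling $N$ vertices at random.

\begin{proof}[Proof of Theorem \ref{thm: density}]
Theorem \ref{thm: extremal} gives $\pi_{\link}(q+1)\le\pi(\cJ_{q+2})\le\rho_q$. If there is a projective plane of order $q$, then equality holds throughout by Proposition \ref{prop: construction}. It remains to construct a plane under the assumption that $\pi(\cJ_{q+2})=\rho_q$.

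By \eqref{eq: uniform} and Theorem \ref{thm: Lagrangian}, there is a sequence of $\cJ_{q+2}$-free $3$-graphs $\cH$, with positive optimal distributions $\mu$, along which $g\to\rho_q$. All asymptotic notation refers to this sequence, with $q$ fixed. Eventually \eqref{eq: dense} holds, so Theorem \ref{thm: Lagrangian} and Lemma \ref{lem: defects} give $\bar\sigma=o(1)$ and $\delta=o(1)$.

Let $w_1=1/N+1/(2N^2)$ and $B=\{x\colon w(x)>w_1\}$. The function $\psi(w)=\tau(1-w)^2+w^2$ has derivative at most $-1$ on $[0,w_0]$, and $\psi(1/N)=\rho_q+(1-\rho_q)/N^2$. For $x\in B$, equation \eqref{eq: link} and the bound $f_x(P(x))\le w(x)^2$ therefore give
\[ g\le\psi(w(x))+2\sigma(x)\le\rho_q-\frac1{4N^2}+2\sigma(x). \]
So $\sigma\ge1/(8N^2)-o(1)$ on $B$, and hence $\mu(B)=o(1)$.

Choose $x_1,\dots,x_N$ independently according to $\mu$. With probability at least
\[ g(1-w_0^2)-3w_0-3\mu(B)\ge1/2, \]
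the vertices $x_1,x_2,x_3$ form an edge, are pairwise non-parallel, and avoid $B$. If $j\le N-1$ and $x_1,\dots,x_j\notin B$, then $x_{j+1}$ avoids $B\cup P(x_1)\cup\dots\cup P(x_j)$ with conditional probability at least
\[ 1-(N-1)w_1-\mu(B)\ge\frac1{2N}-o(1). \]
Thus, with probability bounded away from zero, the $N$ vertices are pairwise non-parallel and span an edge. On the other hand, the probability that some four of them form a defect is at most $N^4\delta=o(1)$. So some $\cH$ in the sequence has $N$ pairwise non-parallel vertices that span an edge and contain no defect. These vertices are distinct, and by Lemma \ref{lem: Kung} they induce the basis hypergraph of a projective plane of order $q$.
\end{proof}

The two corollaries now follow from standard facts.

\begin{proof}[Proof of Corollary \ref{cor: suspension}]
A $3$-graph with $(q+1)$-partite links is $\cS(F)$-free, so $\pi(\cS(F))\ge\pi_{\link}(q+1)$. Also, $\cS(F)$ is contained in a blow-up of $\cJ_{q+2}$, and a hypergraph has the same Tur\'an density as each of its blow-ups (see \cite[Section 2]{Keevash}). So $\pi(\cS(F))\le\pi(\cJ_{q+2})$, and Theorem \ref{thm: density} applies.
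\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: daisy}]
Let $a=1/q$. The bound of Ellis, Ivan, and Leader \cite{EIL} gives
\[ \pi(\cD_r(2,q+2))\ge\prod_{i\ge1}(1-a^i)\ge(1-a)\Big(1-\sum_{i\ge2}a^i\Big)=1-a-a^2. \]
In a $\cD_r(2,q+2)$-free $r$-graph, the link of every $(r-3)$-set is a $\cJ_{q+2}$-free $3$-graph. Averaging over these links, we get
\[ \pi(\cD_r(2,q+2))\le\rho_q=1-a-a^2+\frac{3a^3+2a^4}{1+a+2a^2}\le1-a-a^2+3a^3. \qedhere \]
\end{proof}

\section{Directions for future work}\label{sec: future}

Our results leave three natural ranges of parameters open.

\subsection{Small orders}

The assumption $q\ge1000$ is used only to make the error terms in Section \ref{sec: main} small, and we expect that it can be removed.

\begin{conjecture}\label{conj: small}
For every integer $q\ge2$ we have $\pi(\cJ_{q+2})\le q^2/(q^2+q+2)$.
\end{conjecture}

The case $q=2$ is the conjecture of Bollob\'as, Leader, and Malvenuto \cite{BLM}. The inequality fails for $q=1$, since Frankl and F\"uredi \cite{FranklFuredi} showed that $\pi(\cJ_3)\ge2/7$. The corresponding inequality for $\pi_{\link}(2)$ is the Erd\H{o}s--S\'os conjecture.

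\subsection{Orders without a plane}

Bruck and Ryser \cite{BruckRyser} proved that there is no projective plane of order $q$ if $q\equiv1,2\pmod4$ and $q$ is not a sum of two squares. So the strict inequality in Theorem \ref{thm: density} holds for infinitely many $q$. Our sampling argument says very little about the size of the gap.

\begin{problem}
Is $\pi(\cJ_{t+1})=1-t^{-1}-(2+o(1))t^{-2}$ as $t\to\infty$ through all integers?
\end{problem}

\subsection{Higher uniformities}

For a prime power $q$, the largest density of a $\cD_r(2,q+2)$-free matroid basis hypergraph is asymptotically $\prod_{i=1}^{r-1}\big(1-\frac{q^i-1}{q^r-1}\big)$ \cite{PWW}. When $r=3$ and $q\ge1000$, Theorem \ref{thm: density} shows that the unrestricted density exceeds this by exactly $\rho_q/N^2$, which has order $q^{-4}$. Matroids are not optimal for $q=2$ and $r\to\infty$ either, by recent constructions of Feng \cite{Feng} and Peji\'c \cite{Pejic}. A version of Lemma \ref{lem: lower} in higher rank might show that the difference is always small.

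\begin{problem}
Is there an absolute constant $K$ such that
\[ \pi(\cD_r(2,q+2))\le\prod_{i=1}^{r-1}\Big(1-\frac{q^i-1}{q^r-1}\Big)+\frac{K}{q^4} \]
for all $r\ge3$ and all prime powers $q$?
\end{problem}

\end{document}
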